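\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\P{\mathbb P}
\def\C{\mathbb C}
\def\O{\mathcal O}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cS{\mathcal S}
\def\ev{\mathrm{ev}}
\def\rk{\operatorname{rk}}
\def\Sym{\operatorname{Sym}}
\def\Mor{\operatorname{Mor}}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}
\title[Balanced curves on every smooth Fano hypersurface]{Balanced curves and minimal rational connectedness on every smooth Fano hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{14N25, 14J45, 14M22}

\begin{abstract}
Let $X$ be any smooth complex hypersurface of degree $d$ in $\P^n$, where $2\le d\le n$ and $n\ge 4$. We show that the general member of every family of free rational curves on $X$ has balanced normal bundle, and that such families exist in every degree $e$ with $(n+1-d)e\ge2$. This solves the problem of rational curve interpolation on $X$ for all degrees and all numbers of points.
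\end{abstract}
\maketitle

Five general points of the plane lie on a conic, and $n+3$ general points of $\P^n$ lie on a rational normal curve, as a parameter count predicts. On a smooth hypersurface $X\subset\P^n$ of degree $d\le n$, the same count predicts that $q$ general points lie on a rational curve of degree $e$ exactly when
\[(n+1-d)e\ \ge\ (q-1)(n-2)+2.\tag{$*$}\]
We prove this for every smooth $X$ of degree at least $2$ and dimension at least $3$, in characteristic zero.

By a \emph{rational curve} we mean a morphism $f:C\simeq\P^1\to X$ that is birational onto its image. It is \emph{free} if $f^*T_X$ is globally generated, and a \emph{family} of free curves is an irreducible component of the space of all of them. The curve is \emph{balanced} if $f$ is an immersion and the degrees of the line bundle summands of its normal bundle differ by at most $1$. A free balanced curve can be deformed through $q$ general points whenever $(*)$ holds.

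For \emph{general} $X$, Coskun and Riedl \cite{CR} found balanced curves of each degree $e\le n$, and Ran \cite{R1} reached $e\le 2n-2$. Our starting point is Ran's paper \cite{R2}, which treats high degrees. It shows that a general $X$ contains balanced curves of every degree $e\ge n-1$ when $d=n$, and of the degrees in certain arithmetic progressions, of density about $(n-d)/n$, when $3\le d<n$. Higher genus is considered in \cite{R3}, and the restricted tangent bundle on a general $X$ in \cite{Mi}; see \cite{CLV} for a survey. For special varieties the closest result is Shen's \cite{Sh}: very free families on a Fano threefold of Picard number one are balanced, except for the conics in $\P^3$.

Our results hold for \emph{every} smooth complex hypersurface $X\subset\P^n$ with $2\le d\le n$ and $n\ge4$.
\begin{itemize}
\item In every family of free rational curves on $X$, the general member is balanced (Theorems \ref{small} and \ref{large}).
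\item $X$ contains free balanced curves of every degree $e\ge1$ if $d<n$, and of every degree $e\ge2$ if $d=n$ (Theorem \ref{main}). The range is optimal, since no line is free when $d=n$.
\item For all $e,q\ge1$, there is a rational curve of degree $e$ through $q$ general points of $X$ if and only if $(*)$ holds (Corollary \ref{interp}). In the language of \cite{R2}, $X$ is minimally rationally $(q-1)$-connected for every $q$.
\end{itemize}
Thus, in characteristic zero, both the arithmetic conditions and the generality assumption of \cite{R2} are removed, and the conclusion holds for all free families. Unlike \cite{R2}, we must restrict the characteristic; see Remark \ref{charp}.

Since $X$ is arbitrary, it cannot be degenerated. For $2d>n$ (\S\ref{sec-small}) we argue by contradiction. After blowing up some points, an unbalanced general curve lies in a rationally connected subvariety $S$ of dimension at least $2$ which follows all its deformations. The vanishing of $H^1(\omega_S)$ then lifts a conormal section of the curve from $X$ to $\P^n$, where there is none. The variety $S$ is constructed in \S\ref{sec-env}. It plays the role of the surfaces in \cite{Sh}, and is obtained from Cauchy characteristics, which Hwang and Mok \cite{HM} used for minimal rational curves. Playing exterior powers of a normal sheaf against $H^1(\omega_S)=0$ is an idea from the work of Beheshti and Starr \cite{BS} and Beheshti \cite{Be} on rational surfaces.

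For $2d\le n$ (\S\ref{sec-large}) there is only one family in each degree, so one balanced curve suffices. We construct it by attaching two lines to a balanced curve and letting the points of attachment collide, in the spirit of \cite{ALY}. Auxiliary results are collected in \S\ref{sec-pre} and \S\ref{sec-pre2}, and \S\ref{sec-all} completes the proof of existence.

\section{Preliminaries}\label{sec-pre}
\subsection{Notation}
We work over $\C$. Throughout, $X\subset\P^n$ is a smooth hypersurface of degree $d$, with $2\le d\le n$ and $n\ge4$. Its dimension and index are
\[m=n-1,\qquad i=n+1-d.\]
We write $H$ for the hyperplane class and its pullbacks. On $C\simeq\P^1$, $r\O(k)$ is the sum of $r$ line bundles of degree $k$, and $R_k=H^0(\O(k))$. The normal and conormal bundles of an immersed curve are $N$ and $\check N$. For a curve of degree $e$ on $X$, $N$ has rank $m-1$ and degree $ie-2$. The sum of the summands of $N$ of degree at least $k$ is denoted $N_{\ge k}$. Two subspaces of a vector space are \emph{transverse} if their intersection is zero or their sum is everything.

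\subsection{Free curves}\label{free}
We use the following facts about a smooth projective variety $Z$; see \cite[II.3]{Ko}. Every nonconstant map $\P^1\to Z$ of given degree through a general point is free. A general deformation of a free rational curve misses any given subset of codimension $2$ and is an immersion. It is an embedding if $f^*T_Z$ has at least three positive summands \cite[II.3.14]{Ko}. Conversely, an immersion of $\P^1$ is birational onto its image.

The immersed members of a family of free curves, up to reparametrization, form a smooth variety $M$ with $T_{[C]}M=H^0(N)$. There is a universal curve $\pi:U\to M$, and the evaluation $\ev:U\to Z$ is smooth. The deformations that keep passing through $f(p)$ have tangent space $H^0(N(-p))$. We freely replace $M$ by a dense open subset.

\subsection{Modifications}\label{mod}
A bundle $E$ on $\P^1$ is balanced if and only if $h^0(E(k))\,h^1(E(k))=0$ for all $k$. Let $E$ be balanced, and let $E_p^+\subset E_p$ be its \emph{upper subspace}, the fibre of the summands of top degree. If $\Theta\subset E_p$ is transverse to $E^+_p$, then the sheaf $E'$ of sections with value in $\Theta$ at $p$ is balanced. Indeed, twisting so that the top degree is $0$, we have $H^0(E')=E_p^+\cap\Theta$ and $H^1(E')=E_p/(E_p^++\Theta)$.

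\section{Envelopes of unbalanced curves}\label{sec-env}
The result of this section has nothing to do with hypersurfaces.

\begin{thm}\label{envelope}
Let $f:C\to Z$ be a general member of a family of free rational curves on a smooth projective variety, and suppose $N_{\ge2}\ne0$. Then $f$ factors through a morphism $g:S\to Z$, where $S$ is a smooth projective rationally connected variety of dimension $s\ge2$, such that:

(i) $g$ is an immersion along $C$, and $N':=N_{C/S}$ satisfies
\[N_{\ge2}\subset N'\subset N_{\ge1},\qquad N/N'\simeq r_1\O(1)\oplus r_0\O;\]

(ii) with $N_g=\operatorname{coker}(T_S\to g^*T_Z)$, the restriction $H^0(S,N_g)\to H^0(C,N/N')$ is surjective.
\end{thm}

\begin{proof}
\underline{Step 1}: a foliation on $M$.
We may assume that the splitting type of $N$ is constant on $M$. The spaces $H^0(N_{\ge1})$ form a subbundle $\cH\subset T_M$, and the Lie bracket induces
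\[\lambda:\textstyle\bigwedge^2\cH\to T_M/\cH.\]
Shrinking $M$, we may assume that $\cF=\{w\in\cH:\lambda(w,\cH)=0\}$ is a subbundle. It is involutive by the Jacobi identity.

The curves through a fixed point of $Z$ form an immersed submanifold of $M$ tangent to $\cH$. So $\lambda$ vanishes on $\bigwedge^2H^0(N(-p))$ for every $p\in C$. A section vanishing at two distinct points $p,p'$ is therefore $\lambda$-orthogonal to
\[H^0(N(-p))+H^0(N(-p'))=H^0(N_{\ge1}).\]
Such sections span $H^0(N_{\ge2})$, which thus lies in $\cF_{[C]}$. Write $H^0(N_{\ge1}/N_{\ge2})=R_1\otimes W$. On this space $\lambda$ vanishes on each $\ell\otimes W$, so
\[\lambda(\ell\otimes w,\ell'\otimes w')=(\ell\wedge\ell')\,\gamma(w,w')\]
for a vector-valued symmetric form $\gamma$. Its kernel is $R_1\otimes\ker\gamma$. Hence
\[\cF_{[C]}=H^0(N')\]
for a subbundle $N'\subset N$ of the shape required in (i). Put $s=1+\rk N'\ge2$.

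\underline{Step 2}: the leaves are algebraic.
This is the usual count of sections along a curve with ample normal bundle; compare \cite{Ha}. Let $\Lambda$ be a small connected piece of the leaf through $[C]$. As $N'$ is globally generated, $\ev$ has constant rank $s$ on $\pi^{-1}\Lambda$. Let $Y\subset Z$ be the Zariski closure of $\ev(\pi^{-1}\Lambda)$; it is irreducible.

Embed $Z$ in a projective space, where $C$ has degree $e$, say. Filter the degree $k$ part of the homogeneous coordinate ring of $Y$ by order of vanishing along the fibre $C\subset\pi^{-1}\Lambda$. By the rank theorem, $\ev$ locally maps $\pi^{-1}\Lambda$ submersively onto a manifold in which $C$ has normal bundle $N'$. So the $j$-th graded piece embeds in $H^0((\Sym^j\check N')(ke))$. Since $N'$ is ample, this group is zero for $j>ke$, and has dimension $O(k^{s-1})$ otherwise. Thus $\dim Y=s$.

All curves in the Zariski closure $\bar\Lambda$ lie in $Y$. Choose a member of $\Lambda$ which is a smooth point of $\bar\Lambda$ and meets the smooth locus of $Y$. There, a tangent vector to $\bar\Lambda$ is a section of $N$ lying generically, hence everywhere, in $N'$. So $\dim\bar\Lambda=\dim\Lambda$.

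A foliation with algebraic leaves is given on a dense open set by the fibres of a morphism (see \cite[Lemma 3.2]{AD}). We may therefore assume $\cF=\ker d\tau$ for a smooth morphism $\tau:M\to B$.

\underline{Step 3}: construction of $S$.
The map $(\tau\pi,\ev):U\to B\times Z$ has constant rank $\dim B+s$. It lifts to the normalization $\cS$ of the closure of its image. A small open set of $U$ maps submersively onto a smooth analytic branch of that closure. Hence, along the image of $U$, $\cS$ is smooth and immerses in $B\times Z$. Resolve $\cS$ without changing its smooth locus, and shrink $B$ so that $\cS\to B$ is smooth and projective. Let $S$ be the component of the fibre containing $C$.

Then (i) holds by construction. Since $N'$ is ample, $C$ is very free on $S$, so $S$ is rationally connected. The normal bundle of $S$ in $\cS$ is trivial and maps to $N_g$, so each tangent vector to $B$ at $\tau[C]$ gives a section of $N_g$. For $v\in H^0(N)$, the section given by $d\tau(v)$ restricts on $C$ to $v$ modulo $N'$, because $\ev$ factors through $\cS$. As $H^1(N')=0$, this proves (ii).
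\end{proof}

\section{Case $2d>n$}\label{sec-small}
\begin{thm}\label{small}
If $2d>n$, the general member of every family of free rational curves on $X$ is balanced.
\end{thm}

\begin{proof}
The hypothesis says that $i\le d$. It implies $d\ge3$, so $i\le m-1$. Let $M$ be a family of degree $e$, shrunk so that $N$ and $f^*T_{\P^n}$ have constant splitting types. Suppose $N$ is not balanced, and let $b\ge0$ be the least degree of a summand. Then
\begin{equation}\label{nu}
\nu:=\deg N(-b)=ie-2-(m-1)b\ge2,
\end{equation}
and in particular $b<e$. A nonzero $\xi\in H^0(\check N(b))$ is a surjection $N\to\O(b)$; we also view it as a section of $(f^*\Omega_X)(b)$. The coboundary $\delta$ of the conormal sequence
\[0\to\O_X(-dH)\to\Omega_{\P^n}|_X\to\Omega_X\to0\]
sends it to
\[\delta\xi\in H^1(\O(b-de))=R_{de-b-2}^{\,*}.\]
We have $\delta\xi\ne0$, because $f^*\Omega_{\P^n}\subset(n+1)\O(-e)$ and $b<e$. We obtain a contradiction by proving two statements about the multiplication map
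\begin{equation}\label{mult}
H^0(\O_{\P^n}(d-i))\otimes R_{ie-b-2}\to R_{de-b-2}:
\end{equation}
its image is annihilated by $\delta\xi$, and it is surjective.

\medskip
\emph{The image of \eqref{mult} is annihilated by $\delta\xi$.}
Take distinct points $p_1,\dots,p_b\in C$ mapping to smooth points of $f(C)$, and let $\sigma\in R_b$ vanish at them. The powers $\sigma^{m-2}$ span $R_{(m-2)b}$, and $(m-2)b+\nu=ie-b-2$. So it suffices to show that
\begin{equation}\label{kill}
\delta\xi\,\bigl(f^*G\cdot\sigma^{m-2}\cdot R_\nu\bigr)=0
\end{equation}
for all $\xi\in H^0(\check N(b))$ and all forms $G$ of degree $d-i$. Since the splitting type of $N$ is constant, this is a closed condition on the pointed curve $(C,p_1,\dots,p_b)$.

Let $\beta:Z\to X$ be the blowup of the points $f(p_j)$. The strict transform of $C$ has normal bundle $\tilde N=N(-b)$, and $d\beta$ induces multiplication by $\sigma$ from $\tilde N$ to $N$. The strict transform is free, $\tilde N_{\ge2}\neq0$, and its small deformations are strict transforms of pointed members of $M$. By closedness we may assume it is general in its family on $Z$. Let $g:S\to Z$ and $N'\subset\tilde N$ be given by Theorem \ref{envelope}.

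Regard $\xi\neq0$ as a surjection $\tilde N\to\O$. It kills $N'$, and
\[\ker\xi/N'\simeq r_1\O(1)\oplus(r_0-1)\O\]
has rank $m-1-s$. Take $m-1-s$ sections of this bundle, with determinant $h\in R_{r_1}$. The determinants so obtained span $R_{r_1}$. Extend the sections to sections of $N_g$, by Theorem \ref{envelope}(ii), and apply to their wedge product the natural maps
\[\textstyle\bigwedge^{m-1-s}N_g\to\omega_S\otimes g^*\bigwedge^{m-1}T_Z\to\omega_S\otimes(\beta g)^*\bigwedge^{m-1}T_X .\]
Since $\bigwedge^{m-1}T_X=\Omega_X(iH)$, we obtain
\[\theta\in H^0\bigl(S,\omega_S\otimes(\beta g)^*\Omega_X(iH)\bigr).\]
Along $C$, the first map gives the section $h$ of the line subbundle $\omega_S\otimes T_C\otimes\det(\ker\xi)\simeq\O(r_1)$. The second map is multiplication by $\sigma^{m-2}$ on $T_C\otimes\bigwedge^{m-2}\tilde N$, and carries this line into the line spanned by $\xi$. Thus, up to a nonzero constant,
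\[\theta|_C=\sigma^{m-2}h\,\xi .\]
Now $\delta(G\theta)$ lies in $H^1(S,\omega_S)=H^{s-1}(\O_S)^*$, which is zero because $S$ is rationally connected and $s\ge2$. Restricting to $C$, we find
\[f^*G\cdot\sigma^{m-2}h\cdot\delta\xi=0\quad\text{in}\quad H^1(\omega_S|_C)=R_{\nu-r_1}^{\,*}.\]
Here $\nu-r_1=\deg N'\ge0$. Varying $h$ gives \eqref{kill}.

\medskip
\emph{The map \eqref{mult} is surjective.}
Let $V=\C^{n+1}$ and write the Euler sequence on $C$ as
\[0\to\O(-e)\to V\otimes\O\to\textstyle\bigoplus_{j=1}^n\O(\mu_j)\to0,\]
with $\mu_1\ge\dots\ge\mu_n\ge0$ and $\sum\mu_j=e$. Dualizing shows that $V^*\otimes R_l\to R_{l+e}$ is onto for $l\ge\mu_1-1$.

\underline{Case 1}: $\mu_1\le ie-b-1$. Applying the last remark $d-i$ times gives the surjectivity. Since $\mu_1\le e$ and $b<e$, this case always occurs if $i\ge2$.

\underline{Case 2}: $i=1$ and $b':=e-\mu_1\le b$. Here $d-1=m$, and $e\ge2b+4$ by \eqref{nu}. Let $Q=\bigoplus_{j\ge2}\O(\mu_j)$, of rank $m$ and degree $b'$, and let $A=\ker(V\otimes\O\to Q)$. Then $\check A=\O(a_1)\oplus\O(a_2)$ with $a_1\ge a_2\ge0$ and $a_1+a_2=b'$, and there is an exact sequence
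\begin{equation}\label{A}
0\to\O(-\mu_1)\to\check A\xrightarrow{(g_1,g_2)}\O(e)\to0 .
\end{equation}
We first show, by an argument of Grauert--M\"ulich type, that
\begin{equation}\label{GM}
b'+(m-1)a_2>b .
\end{equation}

The composite $\phi:f^*T_X\to f^*T_{\P^n}\to Q(e)$ has rank at least $m-1$ at every point. The $\mu_j$ are constant on $M$ and $\mu_1>\mu_2$, so $A$ deforms with $f$. A first order deformation $v\in H^0(f^*T_X)$ moves $A$ by a section of $\check A\otimes Q$ whose image in $Q(e)$ is $\phi(v)$. Hence the obstruction
\[o\in\operatorname{Ext}^1(f^*T_X,Q(-\mu_1))\]
to lifting $\phi$ to $\check A\otimes Q$ annihilates $H^0(f^*T_X)$. The summands of $f^*T_X$ have the form $\O(a)$ with $a\ge0$, and those of $Q(-\mu_1)$ have the form $\O(-c-2)$ with $c\ge0$. Since $R_a\otimes R_c\to R_{a+c}$ is onto, Serre duality gives $o=0$.

So $\phi=g_1\phi_1+g_2\phi_2$ with $\phi_j:f^*T_X\to Q(a_j)$. The form $g_1$ has positive degree $e-a_1$, and at a zero of $g_1$ the rank of $\phi_2$ is at least $m-1$. Thus $\bigwedge^{m-1}\phi_2\ne0$. The summands of its target have degree at most $b'+(m-1)a_2$. Its source is an extension of $\det N=\O(e-2)$ by $T_C\otimes\bigwedge^{m-2}N$, so has all summands of degree at least $\min\{e-2,\,2+(m-2)b\}>b$. This proves \eqref{GM}.

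Put $l=e-b-2$ and factor \eqref{mult} as
\[\Sym^mV^*\otimes R_l\to H^0\bigl((\Sym^m\check A)(l)\bigr)\to R_{me+l}.\]
For $k\ge l$ we have $H^1(\check Q(k))=0$, so $V^*\otimes R_k\to H^0(\check A(k))$ is onto. Iterating, the first map is onto. By \eqref{A}, the cokernel of the second embeds in $H^1((\Sym^{m-1}\check A)(l-\mu_1))$. The summands of this bundle have degree at least $(m-1)a_2+b'-b-2\ge-1$, so the group vanishes.
\end{proof}

\section{More preliminaries}\label{sec-pre2}
\subsection{Adjoint bundles and irreducibility}
We need to know that there is only one family in each degree when $2d\le n$. Following the approach of Lehmann and Tanimoto \cite{LT}, we bound families of nonfree curves by means of adjoint bundles on the subvarieties they sweep out. For lines, such dimension and irreducibility statements are due to Beheshti and Riedl \cite{BR} and to Yu \cite{Yu}. We include proofs of the statements we use.

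\begin{lem}\label{vanish}
Let $Y$ be a smooth projective variety and $H$ a big, base point free divisor on it. Suppose $H^0(\omega_Y(aH))=0$ for some $a\ge1$. Then $a\le\dim Y$, and $H^p(\omega_Y(tH))=0$ for $1\le p\le a-1$ and all $t\in\mathbb Z$.
\end{lem}
\begin{proof}
For $t\ge1$ all higher cohomology vanishes, by Kawamata--Viehweg. So the polynomial $\chi(\omega_Y(tH))$, of degree $\dim Y$, has roots $1,\dots,a$, whence $a\le\dim Y$. We now use induction on $a$. For $a\ge2$ a general $Y'\in|H|$ is smooth and irreducible, and we have
\[0\to\omega_Y(tH)\to\omega_Y((t+1)H)\to\omega_{Y'}(tH)\to0 .\]
Taking $t=a-1$ gives $H^0(\omega_{Y'}((a-1)H))=0$. By induction, $H^{p-1}(\omega_{Y'}(tH))=0$ for $1\le p\le a-1$ and $t\le0$. So for such $p,t$, the group $H^p(\omega_Y(tH))$ injects into $H^p(\omega_Y(H))=0$.
\end{proof}

\begin{lem}\label{adjoint}
Let $Y$ be a resolution of a subvariety of $X$ of codimension $c$, where $0<c<m$, and put $a=\max\{c+1,i-c\}$. Then $H^0(\omega_Y(aH))\ne0$.
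\end{lem}
\begin{proof}
Suppose not. We omit pullbacks to $Y$ from the notation. The top exterior power of $T_Y\to T_X$ is a nonzero section of $\omega_Y\otimes\Omega_X^c(iH)$. In view of the sequences
\[0\to\Omega_X^{p-1}(-dH)\to\Omega^p_{\P^n}|_X\to\Omega_X^p\to0,\]
this forces $H^j(\omega_Y\otimes\Omega_{\P^n}^{c-j}((i-jd)H))\ne0$ for some $0\le j\le c$. The Koszul complex is a right resolution of $\Omega^p_{\P^n}$ whose $l$-th term is a sum of copies of $\O_{\P^n}(l-p)$. Hence
\[H^{j-l}\bigl(\omega_Y((i-jd-c+j+l)H)\bigr)\ne0\]
for some $0\le l\le j$. For $l<j$ this contradicts Lemma \ref{vanish}, as $j\le a-1$. For $l=j$ it contradicts our assumption, as $i-c-j(d-2)\le a$.
\end{proof}

Let $\Mor_e$ be the space of maps $\P^1\to X$ of degree $e$. Suppose an irreducible locus $B\subset\Mor_e$, $e\geq 1$, sweeps out a subvariety with resolution $Y$, and $H^0(\omega_Y(aH))\ne0$. The general member of $B$ lifts to a free map to $Y$, so
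\begin{equation}\label{bound}
\dim B\le -K_Y\cdot C+\dim Y\le ae+\dim Y .
\end{equation}

\begin{prop}\label{irred}
If $2d\le n$, then $\Mor_e$ is irreducible for all $e\ge1$.
\end{prop}
\begin{proof}
Here $i>d$. For $Y$ as in Lemma \ref{adjoint} we have $H^0(\omega_Y((i-1)H))\ne0$. Indeed, if $c\le i-2$ this follows from that lemma. Otherwise $\dim Y\le d-1\le i-2$, and it follows from Lemma \ref{vanish}. Nonfree maps do not dominate $X$, so by \eqref{bound} they form a locus of dimension at most $(i-1)e+m-1\le ie+m-2$. The free locus is smooth of dimension $ie+m$.

In the projective space of $(n+1)$-tuples of binary forms of degree $e$, the equation of $X$ defines a scheme $\mathcal Q$ by $de+1$ equations. Its expected dimension is $ie+m$. The complement of $\Mor_e$ in $\mathcal Q$ consists of tuples with a common factor. It is covered by the images of $\Mor_{e-j}\times\P^j$ for $1\le j\le e$, where $\Mor_0=X$, so has dimension at most $ie+m-(i-1)\le ie+m-2$. Thus $\mathcal Q$ is a complete intersection, smooth in codimension $1$. It is connected and normal, hence irreducible.
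\end{proof}

\subsection{Lines through a general point}\label{lines}
Assume $i\ge2$. Let $x\in X$ be general and $T=T_xX$. The directions of the lines through $x$ form a scheme $\cC$ in the projective space of lines in $T$. It is cut out by the Taylor terms $F_2,\dots,F_d$ of the equation of $X$. Each such line $L$ is free, so
\[N_L\simeq(i-2)\O(1)\oplus(d-1)\O .\]
Hence $\cC$ is a smooth complete intersection of type $(2,\dots,d)$ and dimension $i-2$. It spans $T$, and is irreducible if $i\ge3$. The tangent space $T_v\subset T$ to the cone over $\cC$ at $v$ has dimension $i-1$, and is the fibre at $x$ of the positive part of $T_X|_L$. The spaces $T_v^\perp$ form the subbundle
\begin{equation}\label{conormal}
\textstyle\bigoplus_{j=2}^d\O_\cC(1-j)\subset T^*\otimes\O_\cC,
\end{equation}
whose $j$-th summand is spanned by $dF_j$.

\begin{lem}\label{one}
Let $i\ge3$ and let $W\subset T$ be any subspace. For general $v$, $T_v$ is transverse to $W$.
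\end{lem}
\begin{proof}
Otherwise the projection of $\cC$ from $W$ is neither generically finite nor dominant. A hyperplane tangent to the image at a general point is then tangent to $\cC$ along a curve. This gives a nonzero section of the negative bundle \eqref{conormal} over a complete curve, which is impossible.
\end{proof}

Now assume $i>d\ge3$ and fix $0\ne v_0\in T$. For general points $v_1,v_2$ of the cone put $T_j=T_{v_j}$. By Lemma \ref{one}, $v_0\notin T_j$ and $T_1+T_2=T$. Define
\begin{equation}\label{Theta}
\Theta=(T_1+\spn{v_0,v_2})^\perp\oplus(T_2+\spn{v_0,v_1})^\perp\ \subset\ v_0^\perp .
\end{equation}
Since $\cC$ spans $T$, each summand has dimension $d-3$.

\begin{lem}\label{two}
Let $\Xi\subset v_0^\perp$ be any subspace. For general $v_1,v_2$, the subspaces $\Theta$ and $\Xi$ are transverse in $v_0^\perp$.
\end{lem}
\begin{proof}
We may assume $d\ge4$ and, enlarging or shrinking $\Xi$, that the two dimensions are complementary. Then $P=\Xi^\perp$ contains $v_0$ and has dimension $2d-5<m$. Suppose that for general $v_1,v_2$ there is a vector $w\in P\cap\Theta^\perp$ outside $\spn{v_0}$.

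Fix a general $v_1$. Then $v_1\notin P$, $P+T_1=T$ and $\dim P\cap T_1=d-4$. The space $W=(P\cap T_1)+\spn{v_0,v_1}$ has dimension $d-2$, and
\[T/W=P'\oplus T',\]
where $P',T'$ are the images of $P,T_1$, both nonzero. By Lemma \ref{one}, $T_2\cap W=0$. So the cone over $\cC$ maps generically finitely to an irreducible hypersurface $\{\Phi=0\}$ of $T/W$. Let $(a,a')$ be the image of $v_2$. Both components are nonzero, as $\cC$ spans $T$.

If $w\in T_1+\spn{v_0}$, then $w$ lies in $W\cap(T_2+\spn{v_0,v_1})=\spn{v_0,v_1}$, hence in $\spn{v_0}$, which is excluded. So after scaling $v_2-w\in T_1+\spn{v_0}$, and the image of $w$ is $(a,0)$. Since $w\in T_2+W$, this vector is tangent to the hypersurface at $(a,a')$. This holds for general $v_2$, so $\Phi$ is bihomogeneous.

Consequently the projectivized hypersurface contains the line $\ell=\{(sa,ta')\}$. If $d\Phi=(\eta,\eta')$ at $(a,a')$, then $d\Phi$ is proportional to $(t\eta,s\eta')$ along $\ell$. Let $\Gamma$ be the normalization of the complete curve in $\cC$ through $v_2$ lying over $\ell$, and let $\psi:\Gamma\to\ell$ be the projection. The covectors $(t\eta,s\eta')$ embed $\psi^*\O(-1)$ in the pullback of \eqref{conormal}. Because $\psi$ is a linear projection, $\deg\psi\le\deg\O_\cC(1)|_\Gamma$. So the components with $j\ge3$ vanish.

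Thus $dF_2(v_2)$ is proportional to $(\eta,\eta')$, and kills $v_1\in W$. The bilinear form of $F_2$ therefore vanishes on a general pair $(v_1,v_2)$. Since $\cC$ spans $T$, we get $F_2=0$, a contradiction.
\end{proof}

\section{Colliding lines and the case $2d\le n$}\label{sec-large}
\begin{thm}\label{large}
If $2d\le n$, then for each $e\ge1$ there is exactly one family of free rational curves of degree $e$ on $X$, and its general member is balanced.
\end{thm}

We first describe the effect of attaching lines; compare \cite{ALY} and \cite[\S2]{R2}. Let $f:C\to X$ be a free immersed curve. Attach free lines at distinct points $p$ of $C$, to obtain a tree $C'$ mapping to $X$. Assume that at each such point the direction $v_0$ of $C$ is not in $T_v$, where $v$ is the direction of the line $L$.

\begin{lem}\label{attach}
There is a subsheaf $E\subset\check N$ with the following properties.

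(i) It equals $\check N$ away from the points of attachment. At such a point $p$ it has colength $i$ and is defined, in a local trivialization, by
\begin{equation}\label{cond}
\xi(p)\perp T_v,\qquad \xi'(p)(v)=\xi(p)(u),
\end{equation}
where the vector $u$ can be chosen locally holomorphically in $(p,L)$.

(ii) If $E$ is balanced, then $C'$ smooths to a free balanced curve.
\end{lem}
\begin{proof}
Choose coordinates $t,y,z_1,\dots,z_{m-2}$ on $X$, holomorphically in $(p,L)$, in which the branch of $C$ is the $t$-axis and $L$ is the $y$-axis. The conormal bundle $\check N_{C'}$ of the unramified map $C'\to X$ has as local basis the classes of $ty$ and the $z_l$. So $\check N_{C'}|_C\subset\check N$ is generated by $t\,dy$ and the $dz_l$. Likewise $\check N_{C'}|_L\subset\check N_L$ consists of the sections killing $v_0$ at the node. As $v_0\notin T_v$,
\[\check N_{C'}|_L\simeq(i-1)\O(-1)\oplus(d-2)\O .\]
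The values at the node of its global sections form a subspace of the fibre of $\check N_{C'}$, which projects isomorphically onto $(T_v+\spn{v_0})^\perp\subset\spn{dz_l}$.

Let $E$ be the sheaf of sections of $\check N_{C'}|_C$ with values in these subspaces. A section $\xi=\xi_0\,dy+\sum\xi_l\,dz_l$ of $\check N$ lies in $E$ when $\xi(p)\perp T_v$ and $\xi_0'(p)$ equals a certain linear function of $\xi(p)$. Changing the trivialization only changes this function. This proves (i).

Let $\mathcal L$ be the line bundle of degree $1$ on $C$ and $0$ on the lines. By construction $\check N_{C'}\otimes\mathcal L^k$ and $E(k)$ have the same $h^0$. They have the same rank and degree, hence also the same $h^1$. All components of $C'$ are free, so the map can be smoothed \cite[II.7]{Ko}, and the nearby maps are free immersions. Extending $\mathcal L$ over the smoothing, we get (ii) from semicontinuity and \S\ref{mod}.
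\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Here $i>d$. By Proposition \ref{irred} it suffices to find one free balanced curve of each degree. A general line settles $e=1$. In each case below, $C$ is a free balanced curve, deformed so that $x=f(p)$ is a general point of $X$. We write $v_0$ for its direction there, and identify $\check N_p$ with $v_0^\perp$.

\underline{Case 1}: $d=2$. Attach a general line at $p$. Since $T_v+\spn{v_0}=T$, the conditions \eqref{cond} read $\xi(p)=0$, $\xi'(p)(v)=0$. So $E$ is the modification of $\check N(-p)$ along the hyperplane $v^\perp$. As $\cC$ spans $T$, this hyperplane is transverse to the upper subspace, and $E$ is balanced. Induction gives all degrees.

\underline{Case 2}: $d\ge3$, $e=2$. Take for $C$ a line, and attach a general line at $p$. Evaluation identifies $H^0(\check N)$ with $T_{v_0}^\perp$, so $H^0(E)\subset(T_{v_0}+T_v)^\perp=0$.

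The $i$ conditions \eqref{cond} are independent on $H^0(\check N(1))$. Indeed, the first $i-1$ are independent because $\check N(1)$ is globally generated. Choose $\eta\in H^0(\check N)$ with $\eta(p)(v)\ne0$, and multiply it by a linear form vanishing at $p$. The product satisfies the first $i-1$ conditions but not the last. Hence $H^1(E(1))=0$, and $E$ is balanced.

\underline{Case 3}: $d\ge3$, $e\ge3$. By induction take $C$ of degree $e-2$, with a local coordinate $t$ at $p$. Let $L_1,L_2$ be general lines through $x$, with directions $v_1,v_2$. Since $L_2$ is free, it moves in a family of lines through the points $f(\epsilon)$, for $\epsilon$ in a disc $\Delta$. For $\epsilon\ne0$ attach $L_1$ at $t=0$ and the moved line at $t=\epsilon$. Let $E_\epsilon$ be the resulting subsheaf of $\check N$.

Each line defines a quotient of the pullback of $\check N$ to $C\times\Delta$, flat of length $i$ over $\Delta$. Let $\mathcal E$ be the intersection of the two kernels. The quotient by $\mathcal E$ has no torsion over $\Delta$, so is flat. Hence $\mathcal E$ is a vector bundle whose fibres are the $E_\epsilon$ for $\epsilon\neq 0$ and a subsheaf $E_0\subset\check N$ of colength $2i$.

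Let $\xi(t,\epsilon)$ be a local section of $\mathcal E$. By \eqref{cond}, the values $\xi(0,\epsilon)$ and $\xi(\epsilon,\epsilon)$ lie in subspaces which tend to $(T_1+\spn{v_0})^\perp$ and $(T_2+\spn{v_0})^\perp$. These two limits meet in $0$. Therefore $\xi(0,0)=0$, and
\[\partial_t\xi(0,0)=\lim_{\epsilon\to0}\frac{\xi(\epsilon,\epsilon)-\xi(0,\epsilon)}{\epsilon}\]
lies in their direct sum. The second condition in \eqref{cond} shows in the limit that $\partial_t\xi(0,0)$ kills $v_1$ and $v_2$. As $v_j\in T_j$, it lies in the space $\Theta$ of \eqref{Theta}. Thus
\[E_0\subset\{\xi:\ \xi(p)=0,\ \xi'(p)\in\Theta\}.\]
The right side has colength $2(m-1)-2(d-3)=2i$, so equality holds. In other words, $E_0$ is the modification of $\check N(-p)$ along $\Theta$. It is balanced by Lemma \ref{two} and \S\ref{mod}. So $E_\epsilon$ is balanced for small $\epsilon$, and Lemma \ref{attach} gives a free balanced curve of degree $e$.
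\end{proof}

\section{Curves of every degree}\label{sec-all}
\begin{thm}\label{main}
Let $X\subset\P^n$ be any smooth complex hypersurface of degree $d$, with $2\le d\le n$ and $n\ge4$. For every $e$ with $(n+1-d)e\ge2$, $X$ contains free rational curves of degree $e$. The general member of each family of them is balanced, and is nonsingular except possibly when $d=n$ and $e=3$.
\end{thm}

\begin{cor}\label{interp}
Let $e,q\ge1$. The space of $q$-pointed rational curves of degree $e$ through $q$ general points of $X$ is nonempty if and only if $(*)$ holds. It is then smooth of pure dimension $(n+1-d)e-2-(q-1)(n-2)$. In particular, the least degree of a rational curve through $q$ general points is
\[\left\lceil\frac{(q-1)(n-2)+2}{n+1-d}\right\rceil .\]
\end{cor}

\begin{proof}[Proof of Corollary]
Curves through a general point are free, and $q$-pointed free curves form a smooth space of dimension $ie+m-3+q$. Generic smoothness of its map to $X^q$ gives the smoothness, the dimension and the necessity of $(*)$. Conversely, if $(*)$ holds, a balanced curve of degree $e$ has $H^1(N(-q))=0$. So the map to $X^q$ is submersive there, hence dominant.
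\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Balancedness is Theorems \ref{small} and \ref{large}. If $ie\ge4$, a balanced $N$ has at least two positive summands. Then $f^*T_X$ has at least three, and the general curve is embedded. Lines and conics are nonsingular, so only $(i,e)=(1,3)$ is left out. It remains to prove existence.

\underline{Case 1}: $i\ge2$. By \S\ref{lines}, at least two free lines pass through a general point. Given a free immersed curve through that point, attach a line with a different direction. Smoothing gives a free immersed curve of degree one higher.

\underline{Case 2}: $i=1$. A general hypersurface of degree $n$ contains a balanced line and a balanced conic \cite{CR}. Their normal bundles are $(m-2)\O\oplus\O(-1)$ and $(m-1)\O$. So its lines sweep out a divisor and its conics cover it. By specialization, the union $\Sigma$ of the lines on $X$ has dimension at least $m-1$, and every point of $X$ lies on a possibly degenerate conic. No line is free, so $\dim\Sigma=m-1$. A conic through a general point is therefore smooth and free. This gives $e=2$.

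By Lemma \ref{adjoint} with $c=1$ and \eqref{bound}, an irreducible variety of lines sweeping out a divisor has dimension at most $m-2$. (This is also a case of \cite{Yu}.) So outside a closed set $\Sigma'$ of codimension at least $2$, each point of $X$ lies on only finitely many lines.

Let $C$ be a general free curve of degree $e\ge2$ and $x$ a general point of it. Then $C$ misses $\Sigma'$. It meets $\Sigma$ in a finite set, which is nonempty because $X$ has Picard number one. Attach a line $L$ at a point of this set. The space of pointed stable maps of degree $e+1$ sending the marked point to $x$ has dimension at least $e-1$ at $C\cup L$. The nearby maps with reducible domain form a locus of dimension at most $h^0(N(-1))=e-2$, since each nearby deformation of $C$ meets only finitely many lines. Hence $C\cup L$ deforms to a map from $\P^1$ through $x$. This map is birational onto its image because the cycle $C+L$ is reduced, and it is free because $x$ is general. Induction gives every $e\ge2$.
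\end{proof}

\begin{rem}\label{charp}
Theorem \ref{main} fails in positive characteristic. Take the Fermat hypersurface of degree $d=p^r+1<n$ in characteristic $p$, with $r\geq1$. On any line its partial derivatives restrict to combinations of $s^{d-1}$ and $t^{d-1}$. So every line has normal bundle $(n-3)\O(1)\oplus\O(2-d)$, and is neither free nor balanced.
\end{rem}

\end{document}
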